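\documentclass[letterpaper,10pt]{article}
\usepackage[textwidth=125mm,textheight=195mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title{Polynomial quasi-isometry constants for the Teichm\"uller models of fibered hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\psi$ be a pseudo-Anosov map of a closed surface of genus $g$ whose axis in Teichm\"uller space is $\eps$-thick. We show that the bundle of hyperbolic planes over the axis is equivariantly quasi-isometric to the universal cover of the hyperbolic mapping torus, with constant $(g/\eps)^C$ for a universal $C$. Thus the monodromy gives the length of every closed geodesic up to a polynomial factor. The same bound holds in Minsky's model theorem for doubly degenerate manifolds of bounded geometry. We also show that polynomial growth in $g$ and in $1/\eps$ cannot be avoided.
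\end{abstract}

\section{Introduction}

Let $S=S_g$ be a closed orientable surface of genus $g\ge2$, and let $\psi$ be a pseudo-Anosov map of $S$ with stretch factor $\lambda(\psi)$. It acts on the curve complex with asymptotic translation length $\ell_{\C}(\psi)$, and it translates a geodesic in Teichm\"uller space, its \textit{axis}, by $\log\lambda(\psi)$. By Thurston's theorem the mapping torus $M_\psi$ is hyperbolic. A basic problem is to read the hyperbolic metric from $\psi$.

A fibered hyperbolic 3-manifold with first Betti number at least $2$ has fibers of unbounded genus. McMullen \cite{McM} and Kin and Shin \cite{KS} showed that a suitable sequence of its monodromies satisfies
$$\log\lambda(\psi)\asymp\frac1g\qquad\text{and}\qquad \ell_{\C}(\psi)\asymp\frac1{g^2},$$
while the manifold stays the same. A comparison between monodromy and geometry is useful in such a family only if we know how its constants depend on $g$. Polynomial dependence is known for some individual invariants. Futer and Schleimer \cite{FS} obtained it for the size of a cusp, and Aougab, Patel and Taylor \cite{APT} for the comparison of $\ell_{\C}(\psi)$ with the electric circumference of $M_\psi$. Viaggi \cite{Via} gave explicit bounds for the length of the boundary of a subsurface with large projection.

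The metric as a whole is described by the model theorems of Minsky \cite{Min94} and of Brock, Canary and Minsky \cite{BCM}, on which the ending lamination theorem rests. Their proofs use compactness arguments and give no bounds on the constants. In this paper, we prove the first of these theorems with polynomial constants.

Let $q$ be a quadratic differential of area one on $S$. Multiplying horizontal lengths by $e^t$ and vertical lengths by $e^{-t}$ gives flat metrics $q_t$. The hyperbolic metrics $X_t$ conformal to them form a Teichm\"uller geodesic. For $0<\eps\le1$, the geodesic is \textit{$\eps$-thick} if no $X_t$ has an essential loop shorter than $\eps$. Every axis is $\eps$-thick for some $\eps$. Let $d_t$ be the distance defined by $X_t$ on the universal cover $\tS$. The \textit{Teichm\"uller model} $E$ is the graph with vertex set $\tS\times\R$ in which $(x,s)$ and $(y,t)$ are adjacent when
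$$|s-t|\le1\qquad\text{and}\qquad\min\{d_s(x,y),d_t(x,y)\}\le1 .$$
This is the bundle of hyperbolic planes over the geodesic, viewed at unit scale. We write $d_E$ for the path metric on its vertices. The group $\pi_1(S)$ acts on $E$, and if the geodesic is the axis of $\psi$, then so does $\pi_1(M_\psi)$. A map $F:E\to\HH^3$ is a \textit{$K$-quasi-isometry} if its image is $K$-dense and
$$K^{-1}d_E(v,w)-K\le d(F(v),F(w))\le K\,d_E(v,w)+K$$
for all vertices $v,w$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $\psi$ be a pseudo-Anosov map of $S_g$ with $\eps$-thick axis. Then there is a $\pi_1(M_\psi)$-equivariant $K$-quasi-isometry $E\to\HH^3$ with
$$K=(g/\eps)^C .$$
\end{theorem}

Models of this kind go back to Cannon and Thurston \cite{CT}. The existence of some constant $K(g,\eps)$ is due to Minsky, and it does not require the geodesic to be periodic. The statement below combines his model \cite{Min94} with the bounded geometry theorems of Minsky \cite{Min01} and Rafi \cite{Raf}. Other constructions of the model were given by Mosher \cite{Mos} and Bowditch \cite{Bow}.

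\begin{thm}[Minsky, Rafi]\label{thm:Minsky}
Let $N$ be a doubly degenerate hyperbolic structure on $S_g\times\R$ whose ending laminations correspond to the horizontal and vertical foliations of an $\eps$-thick Teichm\"uller geodesic. Then there is a $\pi_1(S_g)$-equivariant $K$-quasi-isometry $E\to\widetilde N=\HH^3$, where $K$ depends only on $g$ and $\eps$.
\end{thm}

Our argument starts from an arbitrary equivariant quasi-isometry and produces one with a polynomial constant, so it also applies here.

\begin{theorem}\label{thm:degenerate}
In Theorem~\ref{thm:Minsky} one can take $K=(g/\eps)^C$ for a universal $C$.
\end{theorem}

Theorem~\ref{thm:main} estimates every closed geodesic of $M_\psi$ from both sides, whether or not it is short, simple, or homotopic into the fiber. Put $\ell_E(\gamma)=\lim_j d_E(v,\gamma^jv)/j$, and let $\ell(\gamma)$ be the translation length of $\gamma$ on $\HH^3$.

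\begin{corollary}\label{cor:lengths}
Let $\psi$ be as in Theorem~\ref{thm:main}. The following hold with $K=(g/\eps)^C$ for a universal $C$.
\begin{enumerate}
\item[(1)] $K^{-1}\ell_E(\gamma)\le\ell(\gamma)\le K\ell_E(\gamma)$ for all $\gamma\in\pi_1(M_\psi)$, and every closed geodesic of $M_\psi$ has length at least $K^{-1}$.
\item[(2)] A periodic orbit of $\psi$ of period $k$ suspends to a loop $\gamma$ with
$$K^{-1}k\log\lambda(\psi)\le\ell(\gamma)\le Kk\log\lambda(\psi).$$
\item[(3)] $\ell_{\C}(\psi)\ge K^{-1}\log\lambda(\psi)$.
\end{enumerate}
\end{corollary}

Apart from the value of $C$, the bound in Theorem~\ref{thm:main} is the best possible in each variable. Let $K(\psi)$ be the infimum of the constants of all equivariant quasi-isometries $E\to\HH^3$.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item[(1)] There are $\eps_0,c>0$ such that for all large $g$, some pseudo-Anosov map $\psi$ of $S_g$ has an $\eps_0$-thick axis and $K(\psi)\ge cg$.
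\item[(2)] For each $g$ there are $c>0$ and pseudo-Anosov maps $\psi_k$ of $S_g$ with $K(\psi_k)\ge c/\eps_k$, where $\eps_k\to0$ is the least systole along the axis of $\psi_k$.
\end{enumerate}
\end{theorem}

The proof rests on the fact that a geodesic triangle in $\HH^3$ has area at most $\pi$, however long its sides are. If a triangulation of the model is straightened in $\HH^3$, a typical short loop therefore crosses few triangles, and by duality it is short in the model. For the opposite direction we find a substitute for this area bound in the flat metric. Both estimates involve the unknown distortion, but only through its logarithm, and this allows us to solve for it.

Several of the tools are familiar. Straightening is due to Gromov and Thurston \cite{Thu}, and Cooper \cite{Coo} used the area of straight triangles to bound volume. We use the simplicial hyperbolic surfaces of Bonahon \cite{Bon} and Canary \cite{Can}, a count of short loops like the one in \cite{APT}, and Mitra's retraction onto ladders \cite{Mit}. No compactness argument enters the exponent $C$, but we do not compute it. Our maps are quasi-isometries rather than homeomorphisms, and we do not treat the model with Margulis tubes of \cite{BCM}, whose constants are independent of $\eps$.

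\section{Backgrounds for Theorems~\ref{thm:main} and \ref{thm:degenerate}}

Fix an $\eps$-thick Teichm\"uller geodesic, and put
$$G=\pi_1(S),\qquad n=g/\eps\ge2 .$$
The letter $C$ denotes a universal constant which may change at each occurrence. Let $\ell_t(\gamma)$ be the translation length of $\gamma\in G$ for $d_t$. We use the following standard facts without further comment.
\begin{itemize}
\item The diameter of $X_t$ is at most $Cn$. Hence $G$ is generated by the elements which move a given point of $(\tS,d_t)$ by at most $Cn$.
\item For $|s-t|\le1$ the identity $(\tS,d_s)\to(\tS,d_t)$ is $e^2$-quasiconformal, and so it is a $C$-quasi-isometry. Hence $d_s+1\le e^{C(|s-t|+1)}(d_t+1)$ for all $s,t$. If a path of length $k$ in $E$ joins $(x,s)$ to $(y,s)$, then $d_s(x,y)\le e^{Ck}$.
\item The $q_t$-distance is at most $(C/\eps)d_t$, by the mean value inequality on embedded disks of radius $\eps/2$.
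\end{itemize}

\subsection{Isometries of hyperbolic space}

\begin{lem}\label{lem:isom}
Let $G$ act on $\HH^2$ or $\HH^3$ by orientation-preserving isometries, so that all nontrivial elements have translation length at least $\delta$, where $0<\delta\le1$.
\begin{enumerate}
\item[(1)] Let $\Sigma\subset G$ be finite. If all elements of $\Sigma\cup\Sigma^2$ have translation length at most $D$, then some point is moved at most $D+C$ by every element of $\Sigma$.
\item[(2)] If $\gamma\ne1$ moves $p$ by at most $D$, then $p$ is within $D+\log(1/\delta)+C$ of the axis of $\gamma$.
\item[(3)] If $a$ and $b$ do not commute, and both move $p$ and $p'$ by at most $D$, then $d(p,p')\le4D+2\log(1/\delta)+C$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is a special case of a theorem of Breuillard and Fujiwara \cite[Theorem~1.4]{BF}. For (2), a point at distance $r$ from the axis satisfies $\sinh(D/2)\ge\cosh r\,\sinh(\delta/2)$.

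For (3), put $r=d(p,p')$, and place $p,p'$ at heights $e^{\pm r/2}$ above the origin in the upper half-space. As matrices in $\mathrm{SL}_2(\mathbb C)$, both $a$ and $b$ have diagonal entries $O(e^{D/2})$ and off-diagonal entries $O(e^{(D-r)/2})$. Hence $aba^{-1}b^{-1}=I+O(e^{2D-r/2})$. This element moves the midpoint of $p$ and $p'$ by at least $\delta$, so $\delta\le Ce^{2D-r/2}$.
\end{proof}

The next lemma is a quantitative form of a trick of Abels, Margulis and Soifer \cite{AMS}.

\begin{lem}\label{lem:axis}
Let $x\in\tS$, $t\in\R$ and $h\in G$. Either $d_t(x,hx)\le n^C$, or there is $u\in G$ with $d_t(x,ux)\le n^C$ such that $hu\neq1$ and the $d_t$-axis of $hu$ passes within $n^C$ of $x$.
\end{lem}

\begin{proof}
Choose pairwise non-commuting elements $a_1,a_2,a_3=a_1a_2$ moving $x$ by at most $Cn$. The displacement of $a_j$ does not increase along a ray from $x$ to a fixed point of $a_j$. Two rays making an angle $\theta$ stay $C$-close for time $\log(1/\theta)$. So by Lemma~\ref{lem:isom}(3), fixed points of different $a_j$ are separated by an angle at least $\theta=\exp(-n^C)$ at $x$.

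Put $u_j=a_j^k$. For a suitable $k\le n^C$, the points $u_j^{\pm1}x$ are at distance at least $B=2\log(1/\theta)+C$ from $x$, and within angle $\theta/10$ of the corresponding fixed points. At most one $u_jx$ is within angle $\theta/4$ of $h^{-1}x$, and at most one $u_j^{-1}x$ is within angle $\theta/4$ of $hx$. Let $u$ be a remaining $u_j$. If $d_t(x,hx)\ge B$, then the $hu$-invariant broken geodesic through $x,hx,hux,huhx,\dots$ has sides at least $B$ and angles at least $\theta/4$. It therefore stays within $\log(1/\theta)+C$ of a geodesic line, which is the axis of $hu$.
\end{proof}

\subsection{Flat metrics along a thick geodesic}

The metric $q_t$ lifts to a CAT(0) metric on $\tS$. It has at most $4g-4$ zeros, whose cone angles sum to at most $12\pi g$. Let $\rho$ be the $q_t$-distance to the set of zeros. Then in $S$ we have
\begin{equation}\label{eq:level}
\operatorname{length}\{\rho=r\}\le12\pi gr,\qquad \operatorname{area}\{\rho\le r\}\le6\pi gr^2 .
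\end{equation}

\begin{lem}\label{lem:flare}
\begin{enumerate}
\item[(1)] Every essential loop has $q_t$-length at least $\exp(-n^C)$.
\item[(2)] If $\gamma\ne1$ and $\ell_s(\gamma),\ell_t(\gamma)\le e^D$, then $|s-t|\le2D+n^C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\eta$ be the least $q_t$-length of an essential loop. Some loop of this length passes through a zero. Let $\eta<r<1/(12g)$ be generic, and let $U$ be the component of $\{\rho<r\}$ containing that loop. Suppose that all components of $\{\rho=r\}$ are inessential. Then $S$ is the union of $U$ and disks bounded by some of them. By \eqref{eq:level} and the isoperimetric inequality in $\tS$, the area of $S$ is at most $6\pi gr^2+36\pi g^2r^2<1$, a contradiction.

So $\{\rho=r\}$ has $X_t$-length at least $\eps$. If $\sigma$ is the density of $X_t$ with respect to $q_t$, then $\eps^2\le12\pi gr\int_{\rho=r}\sigma^2$ by the Cauchy--Schwarz inequality. Dividing by $r$ and integrating gives $\eps^2\log(1/(12g\eta))\le48\pi^2g^2$.

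(2) Let $a$ and $b$ be the horizontal and vertical variations of a $q_0$-geodesic representing $\gamma$. The $q_t$-length of $\gamma$ lies between $\max\{e^ta,e^{-t}b\}$ and $e^ta+e^{-t}b$. Since (1) holds at all times, $ab\ge\exp(-n^C)$. On the other hand, for $s<t$ the hypothesis gives $e^{t-s}ab\le(Ce^D/\eps)^2$.
\end{proof}

\begin{lem}\label{lem:stair}
Let $\gamma\ne1$ and $\ell_t(\gamma)\le D$, where $D\ge1$. Then $\gamma$ is represented by a closed path made of at most $(nD)^C$ segments, alternately vertical and horizontal. In the metric $q_t$, each segment has length at most $n^C$ and distance at least $\exp(-(nD)^C)$ from the zeros.
\end{lem}

\begin{proof}
For $B\ge1$, let $\sigma$ be the conformal metric obtained by dividing the length element of $q_t$ by $\max\{\rho,e^{-B}\}$. By \eqref{eq:level} its area is at most $CgB$. In the annular cover of $X_t$ corresponding to $\gamma$, the $1$-neighborhood of the closed geodesic has area at most $CD$, and it covers each point of $S$ at most $CD/\eps^2$ times. Average over the equidistant curves in this neighborhood and apply the Cauchy--Schwarz inequality. We find a representative $\alpha$ of $\gamma$ with $\sigma$-length at most $CnD\sqrt B$.

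A loop in $\{\rho\le r\}$ is homotopic into a graph whose vertices are the zeros and whose edges have length at most $2r$. If the loop is essential, so is some simple cycle of this graph, which has length at most $8gr$. By Lemma~\ref{lem:flare}(1), $\alpha$ therefore has a point with $\rho\ge\exp(-n^C)$. The $\sigma$-distance from this point to $\{\rho\le e^{-B}\}$ is at least $B-n^C$. So for a suitable $B=(nD)^C$ we have $\rho>e^{-B}$ along $\alpha$.

Cut $\alpha$ into $(nD)^C$ arcs of $\sigma$-length at most $1/20$. An arc starting at $z$ lifts into the Euclidean disk of radius $\rho(z)/10$ about $z$. Replace it by a vertical segment followed by a horizontal segment in that disk.
\end{proof}

\subsection{The quadrant cocycle}

Let $V$ be a set on which $G$ acts freely. We use real alternating chains on the full simplex with vertex set $V$. Since $G$ is torsion-free, it acts freely on simplices. An \textit{invariant chain} is a $G$-invariant chain supported on finitely many orbits of simplices. An invariant 2-cycle defines a class in $H_2(G;\R)$, and we call it \textit{fundamental} if this class is $\pm[S]$.

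Let $z\in\tS$ be a point whose vertical and horizontal leaves contain no zero. These leaves cut $\tS$ into four quadrants. Label the quadrants counterclockwise by the vertices of a unit square in $\R^2$, also taken counterclockwise. For a triple $\Delta$ of points not on the two leaves, define
$$c_z(\Delta)=\text{the signed area of the triangle spanned by the labels of }\Delta .$$
Then $c_z$ is a 2-cocycle, $c_{hz}(h\Delta)=c_z(\Delta)$ for $h\in G$, and $c_z(\Delta)\ne0$ exactly when $\Delta$ occupies three different quadrants. We only apply $c_z$ to triples in a countable $G$-invariant set. We always take $z$ so that its leaves miss this set and the zeros, which is true for almost every $z$.

The \textit{width} of $\Delta$ is the largest transverse measure of the set of vertical leaves separating two of its points. Its \textit{height} is defined in the same way with horizontal leaves. Part (1) below is our substitute for the area bound on hyperbolic triangles.

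\begin{lem}\label{lem:quadrant}
Let $\Delta$ be a triple in $\tS$. Measure lengths and areas in some $q_s$.
\begin{enumerate}
\item[(1)] Suppose that $\Delta$ has diameter at most $e^D$, where $D\ge1$. If $z$ projects outside a certain subset of $S$ of area at most $12e^{-D}$, then $c_z(h\Delta)\ne0$ for at most $CD^2/\eps^2$ elements $h\in G$.
\item[(2)] Suppose that $\Delta$ has width at most $\omega$, and let $R>0$. If $z$ projects outside a certain subset of $S$ of area at most $9\omega R$, then $c_z(h\Delta)=c_{z'}(h\Delta)$ for all $h\in G$ and all $z'$ within $R$ of $z$ on its vertical leaf. The same holds for height and horizontal leaves.
\item[(3)] The value of $c_z$ on any fundamental cycle is a finite sum, equal to $\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For each of the six orderings $(x,y,w)$ of $\Delta$, let $Q$ be the set of $z$ whose vertical leaf separates $x$ from $\{y,w\}$ and whose horizontal leaf separates $w$ from $\{x,y\}$. We have to count the points of a $G$-orbit in $Q$.

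For $z\in Q$, let $a(z)$ be the measure of the vertical leaves separating $\{x,z\}$ from $\{y,w\}$, and let $b(z)$ be the measure of the horizontal leaves separating $\{w,z\}$ from $\{x,y\}$. Both are at most $e^D$. The vertical leaves separating $x$ from $\{y,w\}$ form a segment in the dual tree, so $a(z)$ determines the vertical leaf of $z$. Similarly $b(z)$ determines its horizontal leaf.

A leaf counted by $a(z)$ crosses every leaf counted by $b(z)$, because $x,y,w,z$ realize all four combinations of sides. By the Gauss--Bonnet formula, a quadrilateral cut out by four regular leaves is a Euclidean rectangle. So $z$ is a corner of a rectangle $R_z$ without interior zeros, with Euclidean coordinates $(0,a(z))\times(0,b(z))$. Points of $R_z$ and $R_{z'}$ with the same coordinates are equal.

The part of $Q$ where $\min\{a,b\}\le e^{-2D}$ has area at most $2e^{-D}$. The projections of these six parts form the exceptional set. The rest of $Q$ is covered by $CD^2$ boxes $(A,2A]\times(B,2B]$, and it suffices to show that an orbit has at most $C/\eps^2$ points of $Q$ in each box.

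Pass to the metric $q_t$ in which $A=B$. An element of $G$ carrying one of these points to another has derivative $\pm I$ in our coordinates. So the points fall into two classes, within which the derivative is $I$. Let $z$ and $z'=hz\ne z$ be in the same class, and let $v$ be the difference of their coordinates. By following straight segments from $z$ in $R_z$ and from $z'$ in $R_{z'}$, we see that $hu=u+v$ whenever $u$ and $u+v$ lie in $(0,A)^2$. If $|v|\le A/10$, we obtain an immersed flat cylinder in $(S,q_t)$ with core $h$, circumference $|v|$ and height $A/2$. The Schwarz lemma gives $\eps\le\ell_t(h)\le2\pi|v|/A$. In all cases $|v|\ge\eps A/10$, and the count follows.

(2) The vertical leaves which separate two points of $\Delta$ have measure at most $3\omega/2$. On any other vertical leaf $c_z(\Delta)=0$. As $z$ moves along a vertical leaf, each point of $\Delta$ changes quadrant at most once, so $c_z(\Delta)$ jumps at no more than three places. Remove the intervals of radius $R$ about these places. The removed set has area at most $9\omega R$, and its projection is the exceptional set.

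(3) The flat distance between two points is at most the sum of the measures of the vertical and the horizontal leaves separating them. So if $c_z(\Delta)\ne0$, then $z$ is within twice the diameter of $\Delta$ from $\Delta$. Hence $\sum_hc_{hz}$ is a well-defined $G$-invariant cocycle, and we may evaluate it on any fundamental cycle we like. Take a very fine triangulation of $S$ with generic vertices. Only triangles in a small Euclidean disk about $z$ contribute. The labels along the boundary of this disk go once around the unit square, so the sum is $\pm1$.
\end{proof}

\subsection{Ladders and triangulations in the model}

The next lemma uses Mitra's retraction \cite{Mit}.

\begin{lem}\label{lem:ladder}
Let $\gamma\in G$ be nontrivial. Suppose that a path of length $D$ in $E$ joins a vertex $v=(x,t)$ to $\gamma^av$, where $a\ne0$. Then
\begin{enumerate}
\item[(1)] $D\ge\eps|a|/C$, and
\item[(2)] $d_E((y,t),(\gamma y,t))\le CD$ for every $y$ on the $d_t$-axis of $\gamma$.
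\end{enumerate}
\end{lem}

\begin{proof}
Let $P_s$ be the nearest point projection to the $d_s$-axis of $\gamma$, extended to the points at infinity which are not fixed by $\gamma$. Quasi-isometries of $\HH^2$ coarsely commute with projections to geodesics. So for $|s-s'|\le1$, the maps $P_s$ and $P_{s'}$ differ by at most $C$, and they put two points in the same order along the axis unless their projections are within $C$ of each other. In particular $(x,s)\mapsto(P_sx,s)$ is $C$-Lipschitz on $E$.

Choose $\zeta$ at infinity with $P_t\zeta=y$. Let $f(x,s)$ be the signed distance from $P_s\zeta$ to $P_sx$, divided by $\ell_s(\gamma)$. Then $f\circ\gamma=f+1$. Suppose that an integer $j$ lies between the values of $f$ at the two ends of an edge. Then at either end $(x,s)$, the point $P_sx$ is within $C$ of $\gamma^jP_s\zeta$. It follows that $f$ is $(C/\eps)$-Lipschitz, which proves (1).

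The $\gamma^a$-translates of the given path form a bi-infinite path whose times are within $D$ of $t$. On some edge of it $f$ passes $0$, and within $D+2$ edges of this one $f$ passes $1$. Projecting the part between them gives $d_E((P_s\zeta,s),(\gamma P_{s'}\zeta,s'))\le CD$ for some $s,s'$ within $D$ of $t$. Since $d_E((P_s\zeta,s),(y,t))\le C(|s-t|+1)$, we obtain (2).
\end{proof}

\begin{lem}\label{lem:cross}
Give $S$ a length metric with no essential loop shorter than $\delta\le1$, and a one-vertex triangulation with edges of length at most $L$, where $L\geq1$. Then a path of length $r$ in $\tS$ meets at most $CgL(r+1)/\delta^2$ triangles.
\end{lem}

\begin{proof}
Cut the path and the $6g-3$ edges into pieces of length at most $\delta/3$. A piece of the path meets at most one lift of each piece of an edge.
\end{proof}

Fix $x_0\in\tS$. For $i\in\Z$, let $\T_i$ be a $G$-invariant Delaunay triangulation of the orbit $Gx_0$ for the metric $d_i$. It has $4g-2$ orbits of triangles, and its edges have length at most $Cn$. We name its vertex $hx_0$ by $(h,i)\in G\times\Z$, and we identify this with the vertex $(hx_0,i)$ of $E$. Let $[\T_i]$ be the sum of the positively oriented triangles of $\T_i$.

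\begin{lem}\label{lem:fill}
There is an invariant 3-chain $Z_i$ on $G\times\{i,i+1\}$ with $\partial Z_i=[\T_{i+1}]-[\T_i]$. It has at most $n^C$ orbits of tetrahedra, each of diameter at most $n^C$ in $E$.
\end{lem}

\begin{proof}
Define an equivariant chain map $\varphi$ from $\T_i$ to $\T_{i+1}$ as follows. Send $(h,i)$ to $(h,i+1)$. By Lemma~\ref{lem:cross}, we can send each edge to an edge path of length at most $n^C$. The plane triangulation $\T_{i+1}$ has vertex degree $12g-6>6$, so a closed edge path of length $k$ bounds a 2-chain with at most $Ck$ triangles, all within $Ck$ edges of the path. This defines $\varphi$ on triangles, and $\varphi[\T_i]=[\T_{i+1}]$.

Choose a vertex of each simplex $\sigma$ of $\T_i$ equivariantly. Inductively, let $H\sigma$ be the cone from this vertex over $\varphi\sigma-\sigma-H\partial\sigma$. Then $\partial H+H\partial=\varphi-\mathrm{id}$, and we take $Z_i=H[\T_i]$.
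\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:degenerate}}

Both directions of the comparison use the same duality argument. Let $Z=\sum a_\sigma\sigma$ be an invariant 3-chain on $V$. Its \textit{dual graph} has a node for each tetrahedron $\sigma$ of $Z$, a node for each face $\Delta$ of such a tetrahedron, and an edge $e(\sigma,\Delta)$ from each tetrahedron to each of its faces. Let $c$ be a 2-cochain which is nonzero on only finitely many of these faces, and put
$$\pi(c)=\sum_{\Delta\subset\sigma}a_\sigma\,[\sigma:\Delta]\,c(\Delta)\,e(\sigma,\Delta),$$
where $[\sigma:\Delta]=\pm1$ is the incidence number. Writing $(\partial Z)_\Delta$ for the coefficient of $\Delta$ in $\partial Z$, we have
\begin{equation}\label{eq:dual}
\partial\pi(c)=\sum_\Delta(\partial Z)_\Delta\,c(\Delta)\,\Delta-\sum_\sigma a_\sigma\,c(\partial\sigma)\,\sigma .
\end{equation}

\begin{lem}\label{lem:dual}
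Let $\gamma\ne1$, and let $c$ be nonzero on at most $k$ faces of $Z$. Suppose that $\partial\pi(c)=\gamma w-w$, where $w$ is a finite 0-chain whose coefficients have nonzero sum. Then there is a sequence $v_0,\dots,v_j=\gamma^av_0$ in $V$, with $a\ne0$ and $j\le k$, in which consecutive terms lie in a common tetrahedron of $Z$.
\end{lem}

\begin{proof}
Choose a function $f$ on the nodes with $f\circ\gamma=f+1$. Its coboundary descends to the quotient of the dual graph by $\langle\gamma\rangle$. The chain $\pi(c)$ descends to a cycle, on which this coboundary takes the value $f(\gamma w)-f(w)\ne0$. So it is nonzero on some simple cycle in the support. This simple cycle passes through at most $k$ faces, and it lifts to a path from a face $\Delta$ to $\gamma^a\Delta$ with $a\ne0$. Pick a vertex of each face along the path, the last being $\gamma^a$ times the first.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:degenerate}]
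In both settings $N=\HH^3/G$ is homeomorphic to $S\times\R$, and there is a $G$-equivariant quasi-isometry $F_0:E\to\HH^3$ with unknown constant. For Theorem~\ref{thm:main} this is the \v{S}varc--Milnor lemma applied to $\pi_1(M_\psi)$, and for Theorem~\ref{thm:degenerate} it is Theorem~\ref{thm:Minsky}. We use $F_0$ only for qualitative statements.

There are five steps. In Step 1 we straighten the triangulations $\T_i$ and define a finite number $m$, which is essentially $n$ plus the logarithm of their distortion. In Step 2 we show that short loops in $N$ are short in the model, with bounds polynomial in $m$. In Step 3 we use this to map $\HH^3$ roughly back to the model. In Step 4 we show that short loops on $X_t$ are short in $N$, and deduce that $m\le Cn$. In Step 5 we construct the quasi-isometry.

\vspace{0.5em}
\textbf{Step 1.} (\textit{Straight surfaces})
Let $\delta=\min\{1,\inf_{\gamma\in G\setminus\{1\}}\ell(\gamma)\}$. It is positive by Lemma~\ref{lem:ladder}(1) and the existence of $F_0$.

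Let $\Sigma_i$ be the set of $h$ such that $x_0$ and $hx_0$ span an edge of $\T_i$, and fix $h_i\in\Sigma_i$. Choose $o_i$ on the axis of $h_i$ in $\HH^3$ so that $\max_{h\in\Sigma_i}d(o_i,ho_i)$ is within $1$ of its infimum over this axis. Send $(h,i)$ to $ho_i$, and send each simplex on $G\times\Z$ to the geodesic simplex with the corresponding vertices. We call these simplices \textit{straight}. The straightening of $\T_i$ descends to a homotopy equivalence $Y_i\to N$, where $Y_i$ is $S$ with the induced metric. We also write $Y_i$ for its image.

We choose $o_i$ generically, so that no triangle of $Y_i$ is degenerate. This is possible because degeneracy is an analytic condition which does not hold along the whole axis. Indeed, a triangle with an edge $h_i^{\pm1}$ is degenerate for at most one $o_i$. For any other triangle, the vertices tend to three distinct ideal points as $o_i$ tends to an end of the axis.

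The elements of $\Sigma_i$ move $F_0(x_0,i)$ by an amount bounded independently of $i$. By Lemma~\ref{lem:isom}(2), the number
$$L=\max\Big\{1,\ \sup_i\max_{h\in\Sigma_i}d(o_i,ho_i)\Big\}$$
is finite. By Lemma~\ref{lem:isom}(3), $o_i$ stays at bounded distance from $F_0(x_0,i)$. Since $E/G$ is quasi-isometric to $\R$, the surfaces $Y_i$ exit one end of $N$ as $i\to\infty$ and the other as $i\to-\infty$. Put
$$m=n+\log(L/\delta).$$

The edge $h_i$ of $Y_i$ maps to a closed geodesic, so the cone angle at the vertex is at least $2\pi$. Thus $Y_i$ is locally CAT($-1$). It has area at most $(4g-2)\pi$ and no essential loop shorter than $\delta$. Comparing areas of disks, we see that $Y_i$ has diameter at most $Cg/\delta^2$, and that each of its points lies on an essential loop of length at most $2\log(4g)$. By Lemma~\ref{lem:cross}, if $\gamma$ is represented by a loop of length $r$ on $Y_i$, then
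\begin{equation}\label{eq:rough}
\ell_i(\gamma)\le e^{Cm}(r+1).
\end{equation}
If the loop is based at the vertex, the same bound holds for $d_i(x_0,\gamma x_0)$.

Let $A\subset N$ be a compact connected set which meets at most $k$ of the surfaces $Y_i$. If $Y_i$ misses $A$, consider its algebraic intersection number with a ray from $A$ to a fixed end of $N$. This number takes different values for $i$ near $\infty$ and near $-\infty$. So it takes different values for two surfaces $Y_i,Y_j$ missing $A$ with $0<j-i\le k+1$. The straightening of
$$Z_{ij}=Z_i+\dots+Z_{j-1}$$
then has nonzero degree over the component of $N\setminus(Y_i\cup Y_j)$ containing $A$. We call $[i,j]$ a \textit{window} for $A$. The chain $Z_{ij}$ has at most $n^C(k+1)$ orbits of tetrahedra and faces.

\vspace{0.5em}
\textbf{Step 2.} (\textit{From the hyperbolic manifold to the model})

\begin{claim}\label{claim:transfer}
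Let $A$, $k$ and $[i,j]$ be as above. Let $\gamma\ne1$ and $r\ge1$, and let $U$ be the $r$-neighborhood of the axis of $\gamma$ in $\HH^3$. Suppose that $U/\langle\gamma\rangle\to N$ is at most $\mu$-to-one and has image in $A$. Let $b$ be the least positive integer with $b\,\ell(\gamma)\ge1$. Then there are a vertex $v\in E$ with time in $[i,j]$ and an integer $a\ne0$ such that
$$d_E(v,\gamma^{ab}v)\le n^C(k+1)\,\mu\,b\,e^{-r}.$$
\end{claim}

Let $\phi_s$ be the one-parameter group of screw motions with $\phi_1=\gamma^b$ and rotation angle at most $\pi$ per unit time. Put $l=b\,\ell(\gamma)\ge1$. The speed of this flow on $U$ is at most $Cle^r$, and $U/\langle\gamma^b\rangle$ has volume $\pi l\sinh^2r$. Since a straight triangle has area at most $\pi$, the straight faces of $Z_{ij}$ have total area at most $n^C(k+1)\mu b$ in $U/\langle\gamma^b\rangle$.

For $p\in U$, count the intersections of the arc $\phi_{[0,1]}(p)$ with these faces. By the area formula, the integral of this count over $U/\langle\gamma^b\rangle$ is at most the speed times the total area. So for some $p$ the arc is in general position and crosses at most $n^C(k+1)\mu be^{-r}$ faces.

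Let $c(\Delta)$ be the algebraic intersection number of this arc with the straight face $\Delta$. It vanishes on the faces of $\partial Z_{ij}$, because $A$ misses $Y_i\cup Y_j$. With a suitable orientation, $c(\partial\sigma)=\deg_\sigma(p)-\deg_\sigma(\gamma^bp)$, where $\deg_\sigma$ is the local degree of the straight tetrahedron $\sigma$. By \eqref{eq:dual},
$$\partial\pi(c)=\gamma^bw-w,\qquad w=\sum_\sigma a_\sigma\deg_\sigma(p)\,\sigma .$$
The sum of the coefficients of $w$ is the degree of $Z_{ij}$ over $A$, which is nonzero. Claim~\ref{claim:transfer} now follows from Lemmas~\ref{lem:dual} and \ref{lem:fill}.

We first apply it to show that
\begin{equation}\label{eq:delta}
1/\delta\le m^C .
\end{equation}
We may assume that $\delta$ is small. Take a primitive $\gamma$ with $\ell(\gamma)\le2\delta$. By Meyerhoff's estimate \cite{Mey}, its closed geodesic has an embedded tube of radius $r_0\ge\frac12\log(1/\delta)-C$. Put $r=r_0-\log(4g)-1$. If $r<1$, then \eqref{eq:delta} holds. Otherwise let $A$ be the tube of radius $r$. A loop of length at most $2\log(4g)$ which meets $A$ stays in the embedded tube, so it represents a power of $\gamma$. Hence $\ell_i(\gamma)\le e^{Cm}$ whenever $Y_i$ meets $A$, by \eqref{eq:rough}. By Lemma~\ref{lem:flare}(2), this happens for at most $m^C$ values of $i$. Claim~\ref{claim:transfer} with $\mu=1$ and Lemma~\ref{lem:ladder}(1) give $\eps b/C\le m^Cbe^{-r}$. Thus $e^r\le m^C$, which proves \eqref{eq:delta}.

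Next, a ball of radius $1$ in $N$ meets at most $m^C$ of the surfaces $Y_i$. To see this, let $p$ be a lift of its center. Each $Y_i$ meeting the ball gives an element $h\ne1$ with $d(p,hp)\le2\log(4g)+2$ and $\ell_i(h)\le e^{Cm}$. By volume there are at most $Cg^4/\delta^3$ such elements, and by Lemma~\ref{lem:flare}(2) each occurs for at most $m^C$ values of $i$.

\begin{claim}\label{claim:short}
Let $\Sigma$ be a set of at most $20$ nontrivial elements of $G$ which move a point $p\in\HH^3$ by at most $D$, where $D\ge1$. Then there is $s\in\Z$ with the following property. For each $\gamma\in\Sigma$ there are a vertex $v$ at time $s$ and $a\ne0$ with $d_E(v,\gamma^av)\le(mD)^C$. In particular $\ell_s(\gamma)\le\exp((mD)^C)$.
\end{claim}

Let $A$ be the image in $N$ of the $1$-neighborhoods of the axes of these elements, together with the perpendiculars to the axes from $p$. By Lemma~\ref{lem:isom}(2), $A$ is covered by $(mD)^C$ unit balls, so it meets at most $(mD)^C$ of the $Y_i$. Take a window $[i,j]$ for $A$, and apply Claim~\ref{claim:transfer} with $r=1$, $\mu\le CD/\delta^3$ and $b\le2/\delta$. Moving the resulting vertices to time $s=i$ costs at most $2(j-i)$. This proves Claim~\ref{claim:short}.

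\vspace{0.5em}
\textbf{Step 3.} (\textit{A rough map from $\HH^3$ to the model})

\begin{claim}\label{claim:inverse}
There is a $G$-equivariant assignment $p\mapsto(h_p,t_p)$ from $\HH^3$ to $G\times\Z$ with the following properties, where $x_p=h_px_0$.
\begin{enumerate}
\item[(1)] $d(p,h_po_{t_p})\le m^C$.
\item[(2)] For $s\in\R$ and $T\geq0$, the unit balls about the points $p$ with $|t_p-s|\le T$ project into a subset of $N$ of volume at most $m^C(T+1)$.
\item[(3)] If $d(p,p')\le1$, then $|t_p-t_{p'}|\le m^C$ and $d_{t_p}(x_p,x_{p'})\le\exp(m^C)$.
\end{enumerate}
\end{claim}

Choose a window $[i,j]$ for the unit ball about the image of $p$, with $j-i\le m^C$. The component of $N\setminus(Y_i\cup Y_j)$ containing the ball is covered by straight tetrahedra of $Z_{ij}$. A straight tetrahedron has volume less than $2$, so this component has volume at most $m^C$. Pack disjoint balls of radius $\delta/2$ along a shortest path from the image of $p$ to $Y_i\cup Y_j$. By \eqref{eq:delta}, this path has length at most $m^C$. Let $t_p\in\{i,j\}$ be the index of the surface it reaches. That surface has diameter at most $m^C$, so we can choose $h_p$ satisfying (1). Part (2) holds because the unit ball is covered by straight tetrahedra of the chains $Z_k$ with $|k-t_p|\le m^C$.

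For (3), note that $G$ is generated by loops of length at most $m^C$ at the vertex of $Y_{t_p}$. Conjugate two non-commuting ones by $h_p$. We obtain elements $a_p,b_p$ which move $p$ by at most $m^C$, and which move $x_p$ by at most $\exp(m^C)$ for $d_{t_p}$, by \eqref{eq:rough}. Put $\Sigma=\{a_p,b_p,a_{p'},b_{p'}\}$. By Claim~\ref{claim:short}, there is $s$ such that $\ell_s\le\exp(m^C)$ on $\Sigma\cup\Sigma^2$. Lemma~\ref{lem:flare}(2), applied to $a_p$ and $a_{p'}$, shows that $t_p$ and $t_{p'}$ are within $m^C$ of $s$. By Lemma~\ref{lem:isom}(1), some point of $(\tS,d_s)$ is moved at most $\exp(m^C)$ by all of $\Sigma$. By Lemma~\ref{lem:isom}(3), this point is within $\exp(m^C)$ of both $x_p$ and $x_{p'}$. This proves Claim~\ref{claim:inverse}.

Let $V\subset\HH^3$ be the preimage of a maximal $\delta/4$-separated subset of $N$. Take a fine triangulation of $N$, lift it, and move its vertices equivariantly to nearest points of $V$. We obtain a locally finite $G$-invariant 3-cycle $W$ on $V$ whose straightening has degree one. Its simplices have diameter at most $\delta$, and each point of $V$ lies in at most $C$ of them.

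For $u\in\R$, let $W_u$ be the part of $W$ consisting of the tetrahedra on whose vertices $t_p$ has average at most $u$. Its straightening has degree one near one end of $N$ and zero near the other, by Claim~\ref{claim:inverse}(1). A face occurring in $\partial W_u$ lies in a tetrahedron of $W_u$ and in one of $W-W_u$. So Claim~\ref{claim:inverse} gives the following.
\begin{itemize}
\item[(a)] $\partial W_u$ is a fundamental cycle with at most $m^C$ orbits of faces, and $|t_p-u|\le m^C$ at its vertices.
\item[(b)] $W_{s+T}-W_{s-T}$ is an invariant chain with at most $m^C(T+1)$ orbits of faces, and $|t_p-s|\le T+m^C$ at its vertices.
\end{itemize}

\vspace{0.5em}
\textbf{Step 4.} (\textit{From the model to the hyperbolic manifold})

\begin{claim}\label{claim:apriori}
If $\gamma\in G$ and $\ell_s(\gamma)\le D$ for some $s\in\R$ and $D\ge1$, then $\ell(\gamma)\le(mD)^C$.
\end{claim}

Assume $\gamma\ne1$. All flat measurements below are made in $q_s$. Represent $\gamma$ by the path of Lemma~\ref{lem:stair}, with $2k\le(mD)^C$ sides. Choose $\eta=\exp(-(mD)^C)$ less than a tenth of its distance from the zeros, and less than a tenth of the length of any essential loop. Move each side to a parallel leaf, by independent amounts chosen uniformly in $(-\eta,\eta)$. We obtain a random representative of $\gamma$ with sides of length at most $n^C$. Each corner is uniformly distributed in an embedded square of area $4\eta^2$. Lift the corners to
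$$z_0,\ z_1,\ \dots,\ z_{2k}=\gamma z_0,$$
so that $[z_{2j},z_{2j+1}]$ is vertical and $[z_{2j+1},z_{2j+2}]$ is horizontal.

Put $Z=W_{s+T}-W_{s-T}$ and $y^\pm=\partial W_{s\pm T}$, where $T$ will be chosen below. Thus $\partial Z=y^+-y^-$. Regard faces on $V$ as triples in $\tS$ through $p\mapsto x_p$. By Claim~\ref{claim:inverse}(3), a face with a vertex $p$ has $q_{t_p}$-diameter at most $\exp(m^C)$. By (a) and (b), it follows that
\begin{itemize}
\item the faces of $y^+$ have width at most $\exp(m^C-T)$,
\item the faces of $y^-$ have height at most $\exp(m^C-T)$, and
\item all faces of $Z$ have diameter at most $\exp(m^C+T)$.
\end{itemize}

Apply Lemma~\ref{lem:quadrant}(2), with $R=n^C$, to the faces of $y^+$ for vertical leaves and to the faces of $y^-$ for horizontal leaves. The bound in (a) on the number of their orbits does not depend on $T$. So for a suitable $T=(mD)^C$, the exceptional sets have total area less than $\eta^2/(10k)$. Fix this $T$. Now apply Lemma~\ref{lem:quadrant}(1) to the faces of $Z$, with a parameter $(mD)^C$ so large that these exceptional sets also have total area less than $\eta^2/(10k)$.

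With positive probability no corner lies in an exceptional set. Fix such corners, and put
$$c=\sum_{j=0}^{2k-1}(-1)^jc_{z_j}.$$
This cocycle is nonzero on at most $(mD)^C$ faces of $Z$. Define 0-chains in the dual graph by
$$w^\pm(z)=\sum_\Delta y^\pm_\Delta\,c_z(\Delta)\,\Delta .$$
Since $c_z$ is a cocycle, \eqref{eq:dual} gives $\partial\pi(c_z)=w^+(z)-w^-(z)$. By the choice of the corners,
$$w^+(z_{2j})=w^+(z_{2j+1}),\qquad w^-(z_{2j+1})=w^-(z_{2j+2}).$$
The alternating sum therefore telescopes to
$$\partial\pi(c)=w^-(z_{2k})-w^-(z_0)=\gamma\,w^-(z_0)-w^-(z_0).$$
The coefficients of $w^-(z_0)$ sum to $\pm1$ by Lemma~\ref{lem:quadrant}(3). The tetrahedra of $Z$ have diameter at most $1$ in $\HH^3$. So Lemma~\ref{lem:dual} gives $v\in V$ and $a\ne0$ with $d(v,\gamma^av)\le(mD)^C$, which proves Claim~\ref{claim:apriori}.

We can now solve for $m$. We have $\ell_i\le Cn$ on $\Sigma_i\cup\Sigma_i^2$. By Claim~\ref{claim:apriori} and Lemma~\ref{lem:isom}(1), some point of $\HH^3$ is moved at most $m^C$ by all of $\Sigma_i$. By Lemma~\ref{lem:isom}(2), this point is within $m^C$ of the axis of $h_i$. The choice of $o_i$ gives $L\le m^C$. Together with \eqref{eq:delta}, this shows that
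$$m=n+\log(L/\delta)\le n+C\log m .$$
Since $m$ is finite, we conclude that $m\le Cn$. From now on we replace $m$ by $n$ in all of the estimates above.

\vspace{0.5em}
\textbf{Step 5.} (\textit{The quasi-isometry})
For a vertex $v=(x,t)$, put
$$\Sigma(v)=\{h\in G: d_t(x,hx)\le C_0n\}.$$
We take the universal constant $C_0$ so large that $\Sigma(v)\cap\Sigma(v')$ generates $G$ whenever $v$ and $v'$ are adjacent, and so that $\Sigma_i\subset\Sigma(x_0,i)$. The function $p\mapsto\max_{h\in\Sigma(v)}d(p,hp)$ on $\HH^3$ is proper by Lemma~\ref{lem:isom}(3). Its minimum is at most $n^C$ by Claim~\ref{claim:apriori} and Lemma~\ref{lem:isom}(1). Let $F(v)$ be the circumcenter of the compact set on which the minimum is attained. This definition involves no choices, so $F$ is equivariant under $G$, and under $\pi_1(M_\psi)$ in the setting of Theorem~\ref{thm:main}.

By Lemma~\ref{lem:isom}(3), $F$ is $n^C$-Lipschitz. The same lemma and the bound $L\le n^C$ show that $F(x_0,i)$ is within $n^C$ of $o_i$. So the image of $F$ is $n^C$-dense by Claim~\ref{claim:inverse}(1). It remains to prove that for $D\ge1$,
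\begin{equation}\label{eq:proper}
d(F(v),F(v'))\le D\quad\text{implies}\quad d_E(v,v')\le(nD)^C .
\end{equation}
Indeed, given any $v$ and $v'$, cut the geodesic from $F(v)$ to $F(v')$ into segments of length at most $1$, approximate the division points by points in the image of $F$, and apply \eqref{eq:proper} with $D=n^C$ to consecutive ones. This gives $d_E(v,v')\le n^C(d(F(v),F(v'))+1)$.

To prove \eqref{eq:proper}, write $v=(x,t)$ and $v'=(x',t')$, and choose nontrivial $b\in\Sigma(v)$ and $b'\in\Sigma(v')$. Both move $F(v)$ by at most $(nD)^C$. Claim~\ref{claim:short} and Lemma~\ref{lem:flare}(2) give $|t-t'|\le(nD)^C$. So $v'$ is within $(nD)^C$ of $hv$ for some $h\in G$. Since $F$ is Lipschitz, $h$ moves $F(v)$ by at most $(nD)^C$. We have to bound $d_E(v,hv)$.

If $d_t(x,hx)\le n^C$, there is nothing to prove. Otherwise let $u$ be given by Lemma~\ref{lem:axis}, and put $\gamma=hu$. Then $d_E(v,uv)\le n^C$, so $\gamma$ also moves $F(v)$ by at most $(nD)^C$. Apply Claim~\ref{claim:short} to $\{\gamma,b\}$. The resulting time $s$ is within $(nD)^C$ of $t$, by Lemma~\ref{lem:flare}(2) applied to $b$. Hence a nonzero power of $\gamma$ moves some vertex at time $t$ by at most $(nD)^C$. Since $x$ is within $n^C$ of the $d_t$-axis of $\gamma$, Lemma~\ref{lem:ladder}(2) gives $d_E(v,\gamma v)\le(nD)^C$. Therefore
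$$d_E(v,hv)\le d_E(v,\gamma v)+d_E(uv,v)\le(nD)^C .$$
This proves \eqref{eq:proper}, and with it both theorems.
\end{proof}

\section{Proof of Corollary~\ref{cor:lengths}}

\begin{proof}[Proof of Corollary~\ref{cor:lengths}]
(1) The two inequalities follow by applying Theorem~\ref{thm:main} to $v$ and $\gamma^jv$ and letting $j\to\infty$. If $\gamma\in G$ is nontrivial, then $\ell_E(\gamma)\ge\eps/C$ by Lemma~\ref{lem:ladder}(1). If $\gamma\notin G$, then $\gamma$ shifts time by a nonzero multiple of $\log\lambda(\psi)$. So $\ell_E(\gamma)\ge\log\lambda(\psi)$, which is at least $\log2/(12g-12)$ by Penner's bound \cite{Pen}.

(2) A conjugate of $\gamma$ preserves a line $\{x\}\times\R$ and translates it by $k\log\lambda(\psi)$. Hence $\ell_E(\gamma)=k\log\lambda(\psi)$, and (1) applies.

(3) The geodesic representatives in $N$ of two disjoint simple closed curves lie on a common pleated surface \cite{Thu}. By the lower bound on lengths in (1), this surface has diameter at most $n^C$. So for a simple closed curve $\alpha$, the geodesics representing $\alpha$ and $\psi^j(\alpha)$ are within $n^Cd_{\C}(\alpha,\psi^j(\alpha))$ of each other, where $d_{\C}$ is the distance in the curve complex. They differ by the $j$th power of a generator of the deck group of $N\to M_\psi$. By Theorem~\ref{thm:main}, their distance is at least $n^{-C}j\log\lambda(\psi)$ minus a constant independent of $j$. Divide by $j$ and let $j\to\infty$.
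\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

In both examples we use the inequality $K(\psi)\ge\ell_E(\gamma)/\ell(\gamma)$, together with the asymptotics of core lengths in hyperbolic Dehn filling \cite{NZ}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
Fix a linear Anosov map $A$ of the torus with at least two fixed points. Let $S_g$ be a cyclic cover of degree $g$ which is totally branched over two of them. It has genus $g$. Some power $A^k$ lifts to a pseudo-Anosov map $\psi$ of $S_g$.

The surfaces $X_t$ on the axis of $\psi$ are branched covers of a periodic family of tori which does not depend on $g$. Give each torus the conformal hyperbolic metric with cone angle $\pi$ at the two points. By the Ahlfors--Schwarz lemma, the covering map from $X_t$ does not increase lengths. So there is $\eps_0>0$ such that any loop on $X_t$ shorter than $\eps_0$ projects into a disk containing at most one branch point. Such a loop is inessential, and hence the axis is $\eps_0$-thick.

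The manifold $M_\psi$ covers the orbifold obtained from the mapping torus of $A$ by putting cone angle $2\pi/g$ along the two closed orbits. This orbifold is a filling of a fixed two-cusped hyperbolic manifold along $g$ times a pair of fixed slopes. For large $g$ it is hyperbolic, and its singular geodesics have length $O(1/g)$. The suspension $\gamma$ of a branch point of $S_g$ therefore has $\ell(\gamma)=O(k/g)$. On the other hand, $\ell_E(\gamma)=k\log\lambda(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Fix simple closed curves $a$ and $b$ which fill $S_g$, and put $\psi_k=T_a^kT_b^{-k}$, where $T_a$ and $T_b$ are the Dehn twists. Constants in this proof may depend on $a$ and $b$. In Thurston's construction \cite{Thu88}, the two twists act as parabolics on the Teichm\"uller disk of the square-tiled surface defined by $a$ and $b$. Give this disk curvature $-1$. The axis of $\psi_k$ is a union of segments of length $2\log k+O(1)$ joining translates of the square-tiled surface. So each surface on the axis is $O(k)$-quasiconformal to such a translate, and $\eps_k\ge c/k$.

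The manifold $M_{\psi_k}$ is obtained by $\pm1/k$ fillings of a fixed hyperbolic manifold, namely $S_g\times S^1$ with $a$ and $b$ removed from two different fibers. Hence $\ell(a)=O(1/k^2)$. By Lemma~\ref{lem:ladder}(1), we have $\ell_E(a)\ge c\,\eps_k$. It follows that $K(\psi_k)\ge c\,\eps_kk^2$, which is at least a constant times $k$ and at least a constant times $1/\eps_k$. Since $K(\psi_k)\to\infty$, Theorem~\ref{thm:main} shows that $\eps_k\to0$.
\end{proof}

\begin{thebibliography}{McM00}

\bibitem[AMS95]{AMS}
H.~Abels, G.~A. Margulis, and G.~A. Soifer.
\newblock Semigroups containing proximal linear maps.
\newblock {\em Israel J. Math.}, 91:1--30, 1995.

\bibitem[APT22]{APT}
T.~Aougab, P.~Patel, and S.~J. Taylor.
\newblock Covers of surfaces, Kleinian groups, and the curve complex.
\newblock {\em J. Topol.}, 15, 2022. arXiv:1810.12953.

\bibitem[BCM12]{BCM}
J.~F. Brock, R.~D. Canary, and Y.~N. Minsky.
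\newblock The classification of Kleinian surface groups, II: the ending lamination conjecture.
\newblock {\em Ann. of Math. (2)}, 176:1--149, 2012.

\bibitem[BF21]{BF}
E.~Breuillard and K.~Fujiwara.
\newblock On the joint spectral radius for isometries of non-positively curved spaces and uniform growth.
\newblock {\em Ann. Inst. Fourier}, 71:317--391, 2021.

\bibitem[Bon86]{Bon}
F.~Bonahon.
\newblock Bouts des vari\'et\'es hyperboliques de dimension 3.
\newblock {\em Ann. of Math. (2)}, 124:71--158, 1986.

\bibitem[Bow13]{Bow}
B.~H. Bowditch.
\newblock Stacks of hyperbolic spaces and ends of 3-manifolds.
\newblock In {\em Geometry and topology down under}, Contemp. Math. 597, 2013.

\bibitem[Can96]{Can}
R.~D. Canary.
\newblock A covering theorem for hyperbolic 3-manifolds and its applications.
\newblock {\em Topology}, 35:751--778, 1996.

\bibitem[Coo99]{Coo}
D.~Cooper.
\newblock The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group.
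\newblock {\em Proc. Amer. Math. Soc.}, 127:941--942, 1999.

\bibitem[CT07]{CT}
J.~W. Cannon and W.~P. Thurston.
\newblock Group invariant Peano curves.
\newblock {\em Geom. Topol.}, 11:1315--1355, 2007.

\bibitem[FS14]{FS}
D.~Futer and S.~Schleimer.
\newblock Cusp geometry of fibered 3-manifolds.
\newblock {\em Amer. J. Math.}, 136:309--356, 2014.

\bibitem[KS19]{KS}
E.~Kin and H.~Shin.
\newblock Small asymptotic translation lengths of pseudo-Anosov maps on the curve complex.
\newblock {\em Groups Geom. Dyn.}, 13:883--907, 2019.

\bibitem[McM00]{McM}
C.~T. McMullen.
\newblock Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 33:519--560, 2000.

\bibitem[Mey87]{Mey}
R.~Meyerhoff.
\newblock A lower bound for the volume of hyperbolic 3-manifolds.
\newblock {\em Canad. J. Math.}, 39:1038--1056, 1987.

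\bibitem[Min94]{Min94}
Y.~N. Minsky.
\newblock On rigidity, limit sets, and end invariants of hyperbolic 3-manifolds.
\newblock {\em J. Amer. Math. Soc.}, 7:539--588, 1994.

\bibitem[Min01]{Min01}
Y.~N. Minsky.
\newblock Bounded geometry for Kleinian groups.
\newblock {\em Invent. Math.}, 146:143--192, 2001.

\bibitem[Mit98]{Mit}
M.~Mitra.
\newblock Cannon--Thurston maps for trees of hyperbolic metric spaces.
\newblock {\em J. Differential Geom.}, 48:135--164, 1998.

\bibitem[Mos03]{Mos}
L.~Mosher.
\newblock Stable Teichm\"uller quasigeodesics and ending laminations.
\newblock {\em Geom. Topol.}, 7:33--90, 2003.

\bibitem[NZ85]{NZ}
W.~D. Neumann and D.~Zagier.
\newblock Volumes of hyperbolic three-manifolds.
\newblock {\em Topology}, 24:307--332, 1985.

\bibitem[Pen91]{Pen}
R.~C. Penner.
\newblock Bounds on least dilatations.
\newblock {\em Proc. Amer. Math. Soc.}, 113:443--450, 1991.

\bibitem[Raf05]{Raf}
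K.~Rafi.
\newblock A characterization of short curves of a Teichm\"uller geodesic.
\newblock {\em Geom. Topol.}, 9:179--202, 2005.

\bibitem[Thu79]{Thu}
W.~P. Thurston.
\newblock {\em The geometry and topology of three-manifolds}.
\newblock Lecture notes, Princeton University, 1979.

\bibitem[Thu88]{Thu88}
W.~P. Thurston.
\newblock On the geometry and dynamics of diffeomorphisms of surfaces.
\newblock {\em Bull. Amer. Math. Soc.}, 19:417--431, 1988.

\bibitem[Via25]{Via}
G.~Viaggi.
\newblock Effective length-projection bounds for hyperbolic 3-manifolds diffeomorphic to $S\times\R$.
\newblock arXiv:2504.06097, 2025.

\end{thebibliography}

\end{document}
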